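# Integer programming with bounded variables in time $(m\Delta)^{O(m)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that solves integer programs with $m$ constraints, coefficients of size at most $\Delta$, and arbitrary finite variable bounds in time $(m\Delta)^{O(m)}$ times a fixed polynomial in the input length. The objective may be separable convex, and any number of multiple-choice blocks may be added. This refutes the ILP Hypothesis of Rohwedder and Węgrzycki. It also improves the $k^{O(k^2)}$ algorithms of Knop, Koutecký and Mnich for Closest String, Weighted Set Multicover and Swap Bribery under scoring rules to $k^{O(k)}$.

## 1. Introduction

Knop, Koutecký and Mnich [KKM] solved combinatorial $n$-fold integer programs with $m$ linking constraints with parameter dependence $t^{O(m)}(m\Delta)^{O(m^2)}$, where $t$ is the block size. This gave $k^{O(k^2)}$ algorithms for several unrelated problems. They asked whether that bound is only a feature of their method, and what the true complexity is.

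### Previous results

- **Few constraints.** Without upper bounds on the variables, dependence $(m\Delta)^{O(m)}$ is achievable [EW, JR]. With upper bounds, Eisenbrand and Weismantel [EW] obtained $(m\Delta)^{O(m^2)}$. General $n$-fold algorithms also have an exponent quadratic in $m$ [CEHRW].
- **The ILP Hypothesis.** Rohwedder and Węgrzycki [RW] hypothesized that bounded integer programming with $\Delta=O(1)$ has no $2^{O(m^{2-\varepsilon})}\mathrm{poly}(n)$ algorithm for any $\varepsilon>0$. They proved this equivalent to the same statement for 0/1 programs, binary Closest String, discrepancy minimization and set multicover.
- **Bounds with $n$ in the base.** Dependence $(nm\Delta)^{O(m)}$ is known for $n$ bounded variables [RW], and for $n$ multiple-choice blocks (see [JOS] and its references). Since $n$ can be $2^{\Omega(m)}$, the exponent is again quadratic.
- **Fixed $m$.** Chen, Mao and Zhang [CMZ1] recently obtained dependence $O_{m,\varepsilon}(\Delta^{2m+\varepsilon})$, and then lowered the constant 2 [CMZ2]. These bounds hide a function of $m$, so as stated they give no improvement for $\Delta=O(1)$.

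### New results

All hidden constants below are absolute. We read $(m\Delta)^{O(m)}$ as $(2m\Delta)^{O(m)}$, and $L$ is the input length.

In the *multiple-choice problem* we are given $b\in\mathbb Z^m$ and $n$ disjoint nonempty sets of *options*, called *bricks*. Each option has a rational cost and a vector in $\{-\Delta,\dots,\Delta\}^m$. We must choose one option per brick so that the vectors sum to $b$, at minimum cost.

**Theorem 1.** The multiple-choice problem can be solved deterministically in time $(m\Delta)^{O(m)}L^{O(1)}$.

**Theorem 2.** Let $A,D_1,\dots,D_h$ be integer matrices with $m$ rows and entries bounded by $\Delta$ in absolute value. Let the functions $f_j$ be convex and computable in polynomial time. Then the integer program
$$\min\Big\{\sum_j f_j(x_j)+\sum_\tau c^\tau\!\cdot y^\tau:\ Ax+\sum_\tau D_\tau y^\tau=b,\ \ l\le x\le u,\ \ \mathbf 1\cdot y^\tau=n_\tau,\ \ y^\tau\ge0\Big\},$$
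with all data finite and encoded in binary, can be solved deterministically in time $(m\Delta)^{O(m)}L^{O(1)}$.

**Corollary 3.** The ILP Hypothesis is false. Moreover, the following bounds hold, up to a factor $L^{O(1)}$.

| Problem | Before [KKM, RW] | Now |
|---|---|---|
| Closest String, Farthest String, Optimal Consensus ($k$ strings, any alphabet) | $k^{O(k^2)}$ | $k^{O(k)}$ |
| Weighted Set Multicover ($k$ elements) | $k^{O(k^2)}$ | $k^{O(k)}$ |
| Discrepancy minimization ($k$ sets) | $k^{O(k^2)}$ | $k^{O(k)}$ |
| Swap Bribery, natural scoring protocols ($k$ candidates) | $k^{O(k^2)}$ | $k^{O(k)}$ |
| Swap Bribery, C1 rules | $k^{O(k^4)}$ | $k^{O(k^2)}$ |

Up to the constant in the exponent, Theorem 2 matches the best bound known without upper bounds. For $\Delta=1$, dependence $2^{o(m\log m)}$ would give a subexponential algorithm for 3-SAT [KPW]; see [DRW] on the current status of that barrier. Our results are unconditional.

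Our constant in the exponent is large, so [CMZ1, CMZ2] remain faster for fixed $m$. Theorem 2 covers all applications in Table 1 of [KKM]. It does not cover arbitrary upper bounds or nonlinear costs on the $y$-variables, or general $n$-fold programs.

### Method

We keep a list of $(m\Delta\log n)^{O(m)}$ candidates, one of which is within Hamming distance $R$ of the optimum, and repeatedly halve $R$. *Refinement* reduces $R$ but lengthens the list. *Pruning* shortens the list again.

Pruning is the main new idea. We split the bricks into many parts. On each part, among too many candidates we find one that can be improved after its bricks are replicated (Lemma 8). The optimum admits such an improvement on only a few parts (Lemma 7). A vote over the parts therefore discards candidates safely.

We use pessimistic estimators [Ra], Bogolyubov's Fourier argument [TV], sunflowers of sets with equal sums [ES], and proximity scaling [HS]. In Section 6, balancing only a small family of canonical pieces follows an idea of Chan, as described in [CMZ2].

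## 2. Notation and tools

Let $\Omega$ be the set of all options. In Sections 2–7, $A$ is the matrix whose columns are their vectors. An *assignment on* $I\subseteq[n]$ chooses one option from each brick in $I$. We identify it with its 0/1 vector in $\mathbb Z^\Omega$ and write $x_I$ for restriction. If $I$ is not mentioned, it is $[n]$.

Let $d(x,y)$ be the number of bricks where $x$ and $y$ differ, and put $d_I(x,y)=d(x_I,y_I)$. Then
$$\|x-y\|_2^2=2d(x,y),\qquad \|Ax-Ay\|_\infty\le2\Delta\, d(x,y).$$

Order $\mathbb Z^\Omega$ by cost, breaking ties lexicographically. This total order $\prec$ is compatible with addition. If the instance is feasible, **$z$ denotes the $\prec$-least assignment with $Az=b$**. For every $I$, the restriction $z_I$ is the $\prec$-least assignment on $I$ with image $Az_I$.

**Parameters.** Put $\lambda=\lceil Cm\log_2(2mnΔ)\rceil$ for a large absolute constant $C$, and
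$$M=100\lambda^5,\qquad K=8\lambda^2M,\qquad \Lambda=7\lambda^2MK,\qquad Q=6(m\Lambda)^4\Lambda\Delta,$$
$$\rho=3\lambda K^2\Delta,\qquad q=7\lambda^3K\rho,\qquad G=(\mathbb Z/q\mathbb Z)^m.$$
Call a quantity *moderate* if it is at most $(n\lambda\Delta)^{cm}$, where $c$ is a sufficiently large absolute constant independent of $C$. For large $C$, every moderate quantity is at most $2^\lambda$, and $\lambda\ge\max\{800,m,2\log_2n+1\}$. In particular, $|G|\le2^\lambda$ and $K\le\lambda^8$.

**Local tables.** Fix an assignment $x$, a set $J\subseteq[n]$ and an integer $s$. Among the assignments on $J$ within distance $s$ of $x_J$, keep the $\prec$-least one for each image. Call the resulting set $\mathcal D_s(x,J)$.

This set has at most $(4s\Delta+1)^m$ members, and it contains $z_J$ whenever $d_J(x,z)\le s$. Dynamic programming computes it in time polynomial in $L$ and $(4s\Delta+1)^m$. A state consists of a prefix of $J$, the number of changes, and the change of image.

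**Lemma 4 (Shapley–Folkman rounding).** Let $V_1,\dots,V_n\subset\mathbb Z^k$ be finite sets of $\ell_\infty$-diameter at most $D$. Given a rational $p\in\sum_i\operatorname{conv}V_i$, one can find $v_i\in V_i$ with $\|p-\sum_i v_i\|_\infty\le kD$ in polynomial time.

*Proof.* Writing $p$ as a sum of convex combinations is a linear program with $n+k$ equations. A basic solution has at most $n+k$ nonzero entries, so at most $k$ combinations use more than one point. Replace each of these by one of its points. ∎

**Lemma 5 (balancing).** Let $\mathcal V\subset[-1,1]^n$ be a finite set of rational vectors, let $B$ be a positive integer with $B|\mathcal V|\le2^\lambda$, and let $\varepsilon\in(0,1/2]$ be rational. In time polynomial in $B$ and the input length, one can partition $[n]$ into $B$ possibly empty parts so that every part $I$ and every $v\in\mathcal V$ satisfy
$$\sum_{i\in I}(v_i-\varepsilon|v_i|)\le\frac1B\sum_{i=1}^n v_i+\frac\lambda\varepsilon .$$

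*Proof.* Assign the indices independently and uniformly to parts. Each positive random variable
$$Z_{v,I}=\prod_{i=1}^n\frac{1+\varepsilon v_i\mathbf 1[i\in I]}{1+\varepsilon v_i/B}$$
has expectation 1. Fix the indices one at a time without increasing the conditional expectation of $\sum_{v,I}Z_{v,I}$. That expectation is computed by replacing undecided factors by 1. At the end, every $Z_{v,I}\le2^\lambda$. Take logarithms, and use $v_i^2\le|v_i|$ and $t-t^2\le\ln(1+t)\le t$ for $|t|\le1/2$. ∎

A *character* is a homomorphism $\theta:G\to\mathbb R/\mathbb Z$. There are $|G|$ of them. For $\alpha\in\mathbb R/\mathbb Z$, let $\|\alpha\|$ be its distance from 0. Call $\theta$ *flat* on $S\subseteq G$ if $\|\theta(\sigma)\|\le1/(2\lambda)$ for all $\sigma\in S$.

**Lemma 6 (Bogolyubov-type lemma).** Given $S\subseteq G$, one can find $\sigma_1,\dots,\sigma_t\in S$, with $t\le2\lambda^2$, that have the following property. If $g\in G$ satisfies $\|\theta(g)\|\le1/4$ for every $\theta$ flat on $S$, then $g=\sum_a k_a\sigma_a$ with integers $|k_a|\le\lambda$. The elements and the coefficients are computable in time polynomial in $|G|$.

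*Proof.* Put $\gamma=1/(2\lambda)$ and start with $Y=\{0\}$. While some $\sigma\in S$ satisfies $|Y\cup(Y+\sigma)|\ge(1+\gamma)|Y|$, record $\sigma$ and replace $Y$ by this union. Since $(1+\gamma)^{1/\gamma}\ge2$, there are at most $\lambda/\gamma=2\lambda^2$ steps. Every element of $Y$ is a 0/1 combination of the recorded elements.

Let $\phi(\theta)=|Y|^{-1}\sum_{y\in Y}e^{2\pi i\theta(y)}$. At termination, every $\sigma\in S$ satisfies
$$4\|\theta(\sigma)\|\,|\phi(\theta)|\le|1-e^{2\pi i\theta(\sigma)}|\,|\phi(\theta)|\le\frac{|Y\triangle(Y+\sigma)|}{|Y|}<2\gamma .$$
Thus $|\phi(\theta)|<1/2$ unless $\theta$ is flat. For independent uniform $y_j,y_j'\in Y$, Fourier inversion gives
$$|G|\cdot\Pr\Big[\sum_{j=1}^\lambda(y_j-y_j')=g\Big]=\sum_\theta|\phi(\theta)|^{2\lambda}\cos(2\pi\theta(g))\ge1-|G|4^{-\lambda}>0 .$$
Here the trivial character contributes 1, and every flat character contributes a nonnegative amount. So the required coefficients exist. Dynamic programming over $G$ finds them. ∎

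## 3. The optimum is stable on most parts

An assignment $x$ on $I$ is **unstable** if there are assignments $y^1,\dots,y^\Lambda$ on $I$ with
$$\sum_a Ay^a=\Lambda Ax\qquad\text{and}\qquad\sum_a y^a\prec\Lambda x .$$
A witness with a smaller number in place of $\Lambda$ also suffices, since we can pad it with copies of $x$.

**Lemma 7.** There are no $Q$ disjoint sets $I_1,\dots,I_Q\subseteq[n]$ such that every $z_{I_j}$ is unstable.

*Proof.* Suppose there are, with witnesses $y^{j,a}$ indexed by $a\in\mathbb Z/\Lambda\mathbb Z$. Put $k=m\Lambda$ and
$$v_j=\big(A(y^{j,a}-z_{I_j})\big)_a\in\mathbb Z^k .$$
The $\Lambda$ blocks of $v_j$ sum to zero.

In each brick of $I_j$ separately, we may cyclically shift the options among the $\Lambda$ witnesses. This preserves $\sum_a y^{j,a}$. The possible contributions of one brick to $v_j$ have diameter at most $2\Delta$, and the average of $v_j$ over all shifts is zero. By Lemma 4 we may assume $\|v_j\|_\infty\le2k\Delta$.

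There are at least $(Q/k)^k$ subsets of $[Q]$ of size $k$. The corresponding sums of the $v_j$ take at most $(5k^2\Delta)^k$ values. So at least $(6k\Lambda/5)^k>k!\,\Lambda^k$ subsets have the same sum.

The sunflower lemma [ER] states that among more than $k!(\Lambda-1)^k$ distinct $k$-sets, some $\Lambda$ have all pairwise intersections equal. Removing this common intersection leaves disjoint nonempty sets $P_a\subseteq[Q]$, for $a\in\mathbb Z/\Lambda\mathbb Z$, on which the $v_j$ have the same sum $v$. Write $v=(v^a)_a$ in blocks, so that $\sum_a v^a=0$.

For each $e\in\mathbb Z/\Lambda\mathbb Z$, define
$$z^e=z+\sum_a\sum_{j\in P_a}(y^{j,a+e}-z_{I_j}).$$
This is an assignment, and $Az^e=b+\sum_a v^{a+e}=b$. Moreover,
$$\sum_e(z^e-z)=\sum_{j\in\bigcup_a P_a}\Big(\sum_{a'} y^{j,a'}-\Lambda z_{I_j}\Big)\prec0 .$$
Hence some $z^e\prec z$, a contradiction. ∎

## 4. The exchange lemma

Let $x,y$ be assignments on $I$. A **link** from $x$ to $y$ is a vector
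$$w(x,y)=K(y-x)-g(x,y),\qquad g(x,y)=\sum_{i\in I}\omega_i\,(y-x)_{\{i\}},\quad\omega_i\in\{-1,0,1\},$$
such that $\|Aw(x,y)\|_\infty\le\rho$. We always take $w(y,x)=-w(x,y)$ and $w(x,x)=0$.

**Lemma 8.** Let $\mathcal F$ be a set of more than $|G|^8$ assignments on $I$, with a link given for every pair. Then an unstable member of $\mathcal F$ can be found in time polynomial in $|\mathcal F|$ and $L$.

*Proof.* For $\mathcal C\subseteq\mathcal F$, let $S(\mathcal C)$ consist of the vectors
$$w(x,y)\qquad\text{and}\qquad j\big(w(x,y)+w(y,y')+w(y',x)\big),$$
where $x,y,y'\in\mathcal C$ and $1\le j\le K$. The terms $K(y-x)$ cancel around a triangle. Consequently every $\sigma\in S(\mathcal C)$ has these properties:

- $\|\sigma\|_\infty\le3K$ and $\|A\sigma\|_\infty\le3K\rho$.
- Its entries sum to zero in each brick.
- It is supported on options used by the at most three members that define it.

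For $\sigma\in\mathbb Z^\Omega$, abbreviate $\theta(A\sigma\bmod q)$ to $\theta(\sigma)$. Call $\theta$ an *obstruction* for $\mathcal C$ if it is flat on $S(\mathcal C)$ and $\|\theta(w(x,y))\|>1/(4M)$ for some $x,y\in\mathcal C$. We can search for obstructions by enumeration.

**Step 1: find a subfamily with no obstruction.** Start with $\mathcal C_0=\mathcal F$. Suppose $\mathcal C_{h-1}$ has an obstruction $\theta_h$. Fix $x_0\in\mathcal C_{h-1}$ and divide $\mathbb R/\mathbb Z$ into $K$ equal arcs. Group the members $x$ by the arc containing $\theta_h(w(x_0,x))$, and let $\mathcal C_h$ be a largest group.

Let $\alpha$ be the value of $\theta_h$ on a triangle sum in $\mathcal C_{h-1}$. Flatness gives $\|j\alpha\|\le1/(2\lambda)$ for all $j\le K$. By induction, $\|j\alpha\|=j\|\alpha\|$ for these $j$, so $\|\alpha\|\le1/K$. Applying this to the triangle $x_0,x,y$ gives
$$\|\theta_h(w(x,y))\|\le2/K\qquad\text{for all }x,y\in\mathcal C_h.\tag{1}$$

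We claim that after $r$ steps, the $\lambda^r$ characters $\sum_{a\le r}j_a\theta_a$ with $0\le j_a<\lambda$ are distinct. By induction, $\lambda^{r-1}\le|G|\le2^\lambda$, so $r-1\le\lambda$. A coincidence would give a relation
$$\sum_{a\le h}j_a\theta_a=0,\qquad h\le r,\quad|j_a|<\lambda,\quad j_h\ne0 .$$
Choose a link $w$ between members of $\mathcal C_{h-1}$ with $1/(4M)<\|\theta_h(w)\|\le1/(2\lambda)$. Then
$$\|j_h\theta_h(w)\|=|j_h|\,\|\theta_h(w)\|>\frac1{4M}.$$
On the other hand, (1) gives
$$\Big\|\sum_{a<h}j_a\theta_a(w)\Big\|\le\frac{2\lambda^2}K=\frac1{4M}.$$
These two bounds contradict the relation, which proves the claim.

The process therefore stops after $r$ steps with $K^r\le\lambda^{8r}\le|G|^8$. The final family $\mathcal C$ has no obstruction, and $|\mathcal C|\ge|\mathcal F|/K^r>1$.

**Step 2: correct the links.** Apply Lemma 6 to the image of $S(\mathcal C)$ in $G$, obtaining $\sigma_1,\dots,\sigma_t\in S(\mathcal C)$. Let $x,y\in\mathcal C$. Every flat $\theta$ satisfies $\|\theta(Mw(x,y))\|\le1/4$. Hence we find $f(x,y)=\sum_a k_a\sigma_a$, with $|k_a|\le\lambda$, such that
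$$Af(x,y)\equiv MAw(x,y)\pmod q .$$
The two sides differ by at most $6\lambda^3K\rho+M\rho<q$ in each coordinate, so they are equal. Also $\|f(x,y)\|_\infty\le6\lambda^3K$. Choose these vectors so that $f(y,x)=-f(x,y)$ and $f(x,x)=0$.

**Step 3: exchange.** Let $\mathcal T\subseteq\mathcal C$ consist of the members defining $\sigma_1,\dots,\sigma_t$, together with any two distinct members. Then $2\le T:=|\mathcal T|\le7\lambda^2$. For $x\in\mathcal T$, put
$$u_x=\sum_{y\in\mathcal T}\big(Mw(x,y)-f(x,y)\big).$$
Then $Au_x=0$, and $\sum_x u_x=0$ by antisymmetry. Furthermore,
$$MKT\,x+u_x=MK\sum_{y\in\mathcal T}y-\sum_{y\in\mathcal T}\big(Mg(x,y)+f(x,y)\big).\tag{2}$$
The last sum is supported on options used by members of $\mathcal T$. Its entries have absolute value at most
$$T(M+6\lambda^3K)<K+42\lambda^5K<MK .$$
So the integer vector (2) is positive on every option used by a member of $\mathcal T$, and zero elsewhere. Its entries sum to $MKT$ in each brick of $I$. It is therefore a sum of $MKT\le\Lambda$ assignments on $I$.

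Some member of $\mathcal T$ uses an option that $x$ does not, so $u_x\ne0$. The vectors $u_x$ are nonzero and sum to zero, so one of them satisfies $u_x\prec0$. That $x$ is unstable. ∎

## 5. Pruning

A list of assignments has **radius $R$** if some member is within distance $R$ of $z$.

**Lemma 9.** Given a list $\mathcal L$ of moderate size and an integer $R$ with $Q\le R\le n$, one can compute a sublist of size at most $2|G|^8$ that has radius $5\lambda KR$ whenever $\mathcal L$ has radius $R$. The time is polynomial in $|\mathcal L|$, $|G|$ and $L$.

*Proof.* Delete every $x$ with $\|Ax-b\|_\infty>2\Delta R$. No member within distance $R$ of $z$ is deleted. Put $B=4R$.

We first construct a partition of $[n]$ into $B$ parts such that, for all remaining $x,y$ and every part $I$:

- **(a)** a link from $x_I$ to $y_I$ can be computed;
- **(b)** if $d(x,y)>\lambda KB$, then $x_I\ne y_I$.

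**Test vectors.** Fix a pair $x,y$, and write $a_i=A(y-x)_{\{i\}}$. Then $\|a_i\|_\infty\le2\Delta$ and $\|\sum_i a_i\|_\infty\le B\Delta$. Define a norm on $\mathbb R^m$ by
$$N(\eta)=2\Delta\|\eta\|_1+\frac1B\sum_{i=1}^n|\eta\cdot a_i| .$$
Let $\mathcal N$ be a finite subset of its unit ball that contains $0$, is symmetric under negation, and is within $N$-distance $\delta=1/(100K^2\lambda)$ of every point of the ball.

Such a net of size $(m/\delta)^{O(m)}$ can be computed as follows. The unit ball is a rational polytope with a polynomial-time separation oracle. The ellipsoid method computes, in polynomial time, concentric inner and outer ellipsoids for it whose ratio is $m^{O(1)}$ [GLS, §4.6]. Take a grid of mesh $\delta/m^{O(1)}$ in rational coordinates in which these ellipsoids are approximately balls, and keep the grid points in the unit ball.

For this pair, use the following test vectors in $[-1,1]^n$:

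- $(\eta\cdot a_i)_i$ and $\pm(|\eta\cdot a_i|)_i$, for each $\eta\in\mathcal N$;
- $-\mathbf 1_D$, where $D$ is the set of bricks where $x$ and $y$ differ.

Apply Lemma 5 with $\varepsilon=1/(10K)$ to the test vectors of all pairs. Their number is moderate, and is polynomial in $|\mathcal L|$ and $|G|$. For the vectors $-\mathbf 1_D$ use $\varepsilon=1/K$ instead; the proof of Lemma 5 allows a separate $\varepsilon$ for each vector.

**Proof of (b).** If $D\cap I=\emptyset$, the inequality for $-\mathbf 1_D$ reads $0\le-|D|/B+\lambda K$.

**Proof of (a).** Fix a part $I$ and put
$$h(\eta)=\sum_{i\in I}|\eta\cdot a_i|,\qquad\bar h(\eta)=\frac1B\sum_{i=1}^n|\eta\cdot a_i|,\qquad a=\sum_{i\in I}a_i .$$
We will bound $K\eta\cdot a-h(\eta)$ in terms of $\|\eta\|_1$. For this purpose, add to the test vectors those of the same form that come from a $\delta$-net $\mathcal N'$ for the rescaled norm
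$$N'(\eta)=2\Delta\|\eta\|_1+\bar h(\eta)/W,\qquad W=100\lambda K^2 .$$
This net is constructed in the same way, and its test vectors also lie in $[-1,1]^n$.

For $\eta\in\mathcal N'$, Lemma 5 with $\varepsilon=1/(10K)$ gives
$$(1-\varepsilon)h\le\bar h+10\lambda K,\qquad\bar h\le(1+\varepsilon)h+10\lambda K,\qquad\eta\cdot a\le\varepsilon h+\tfrac12+10\lambda K .$$
Since $\bar h\le W$ on the unit ball of $N'$, the first inequality gives $h\le2W$ on $\mathcal N'$. As $h$ is a seminorm, it follows that $h\le2WN'/(1-\delta)\le3WN'$ everywhere. Also $|\eta\cdot a|\le h(\eta)$.

Passing from a point of the unit ball to a nearby net point therefore changes each of $h$, $\bar h$ and $\eta\cdot a$ by at most $3W\delta=3$. So every $\eta$ with $N'(\eta)=1$ satisfies
$$K\eta\cdot a-h(\eta)\le\frac W2-\frac{\bar h(\eta)}2=W\Delta\|\eta\|_1 .$$
Indeed, at a net point the left side is at most $-0.9h+K/2+W/10\le-\bar h/2+W/5$, and the total rounding error is at most $3K+5<W/5$. By homogeneity, $K\eta\cdot a-h(\eta)\le W\Delta\|\eta\|_1$ for all $\eta$.

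Now $h$ is the support function of $\sum_{i\in I}[-a_i,a_i]$. By duality, $Ka$ is within $\ell_\infty$-distance $W\Delta$ of this set. Find a nearest point by linear programming, and round it by Lemma 4 with $V_i=\{-a_i,0,a_i\}$. This gives $\omega_i\in\{-1,0,1\}$ with
$$\Big\|Ka-\sum_{i\in I}\omega_ia_i\Big\|_\infty\le W\Delta+4m\Delta\le101\lambda K^2\Delta .$$

Lemma 8 holds for any polynomially bounded value of $\rho$, provided $q=7\lambda^3K\rho$. **We therefore run the algorithm with the constant 3 in the definition of $\rho$ replaced by 101.** This proves (a).

**Voting.** For each part $I$, form the set of distinct restrictions $x_I$ of the remaining members. Use Lemma 8 to delete unstable restrictions until at most $|G|^8$ survive. Call $x$ *viable* if its restriction survives on at least $B/2$ parts. Output a maximal family of viable members with pairwise distances greater than $\lambda KB$.

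By (b), the output members have distinct restrictions on every part. Each accounts for at least $B/2$ of the at most $B|G|^8$ survivors. So there are at most $2|G|^8$ of them.

Suppose $d(x,z)\le R$. Then $x_I\ne z_I$ on at most $R$ parts. By Lemma 7, $z_I$ is unstable on fewer than $Q\le R$ parts. Thus $x$ is viable. By maximality, some output member is within distance $\lambda KB+R\le5\lambda KR$ of $z$. ∎

## 6. Refinement

**Lemma 10.** Given an assignment $x$ and $R\le n$, one can compute a list of $(\lambda\Delta)^{O(m)}$ assignments that has radius $R/(10\lambda K)$ whenever $d(x,z)\le R$. The time is $(\lambda\Delta)^{O(m)}L^{O(1)}$.

*Proof.* Put $\varepsilon=1/(3000\lambda^2K)$ and $s=\lambda/\varepsilon^2$. We repeatedly halve the set of bricks, guess $z$ on the last set, and lift the guess back.

**Halving.** Suppose we have $H\subseteq[n]$ and $r>s$ with $d_H(x,z)\le r$. Initially $H=[n]$ and $r=R$.

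A *piece* is a member of $\mathcal D_s(x,J)$, where $J$ is an interval of consecutive elements of $H$. Let $\mathcal Y$ be the set of assignments on $H$ that are concatenations of at most $\lceil r/s\rceil\le2r/s$ pieces. Cutting $H$ into intervals with at most $s$ differences each shows that $z_H\in\mathcal Y$.

Consider all sets $D$ of the following two kinds:

- the bricks where a piece differs from $x$;
- the bricks where two pieces are both defined and differ.

Their number is $n^{O(1)}(\lambda\Delta)^{O(m)}$, and each has size at most $2s$. Apply Lemma 5 to their indicator vectors with $B=2$. We obtain $H=H'\sqcup H''$ such that each half contains at most $|D|/2+3\varepsilon s$ elements of each $D$. Summing over the pieces of $z_H$ gives
$$d_{H'}(x,z)\le r':=(1/2+6\varepsilon)r .$$
The interval partitions of two members of $\mathcal Y$ have at most $4r/s$ nonempty intersections. Therefore
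$$|d_{H'}(y,y')-d_{H''}(y,y')|\le24\varepsilon r\qquad\text{for all }y,y'\in\mathcal Y.\tag{3}$$

Continue with $(H',r')$ until $r\le s$. This takes at most $\lambda$ levels. At the last level, $z_H\in\mathcal D_s(x,H)$. We lift every member of this table as follows.

**Lifting.** Suppose $p'$ is a vector on the options of $H'$ with $\|p'-z_{H'}\|_2^2\le e'$. Compute
$$p\in\operatorname{conv}\mathcal Y\quad\text{minimizing}\quad\|p_{H'}-p'\|_2^2 .$$
The members of $\mathcal Y$ are paths in an acyclic graph. Its nodes record a position and the number of pieces used, and its arcs are pieces. So this is a convex quadratic program over a flow polytope of size $(\lambda\Delta)^{O(m)}L^{O(1)}$. Rational convex quadratic programs can be solved exactly in polynomial time [KTK].

The vector $p_{H'}$ is the projection of $p'$ onto a convex set containing $z_{H'}$. Hence $\|p_{H'}-z_{H'}\|_2^2\le e'$.

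Write $p$ as the mean of a distribution on $\mathcal Y$, and draw $y,y'$ independently from it. For $F\in\{H',H''\}$,
$$\|p_F-z_F\|_2^2=\mathbb E\langle y_F-z_F,\,y'_F-z_F\rangle=\mathbb E\big[d_F(y,z)+d_F(y',z)-d_F(y,y')\big].$$
By (3), the values for $H'$ and $H''$ differ by at most $72\varepsilon r$.

To control bit lengths, round the entries of $p$ to multiples of $1/(2|\Omega|)$ in $[0,1]$. This adds at most $1\le\varepsilon r$ to the squared error. The new squared error $e$ thus satisfies
$$e\le2e'+73\varepsilon r,\qquad\text{that is,}\qquad\frac er\le(1+12\varepsilon)\frac{e'}{r'}+73\varepsilon .$$

**Rounding.** The correct guess starts with error 0. Since $(1+12\varepsilon)^\lambda<2$, it lifts to a vector $p$ with $\|p-z\|_2^2\le146\lambda\varepsilon R$.

In each brick, choose an option with the largest entry of $p$. If this choice differs from $z$, the brick contributes at least $1/2$ to the squared error. So the resulting assignment is within distance $292\lambda\varepsilon R\le R/(10\lambda K)$ of $z$. ∎

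## 7. Proof of Theorem 1

Start with one arbitrary assignment and $R=n$. While $R>10\lambda KQ$, do the following.

1. Apply Lemma 10 to every member and take the union of the lists. The union has radius $R_1=\lfloor R/(10\lambda K)\rfloor\ge Q$.
2. Apply Lemma 9 with $R_1$. The result has at most $2|G|^8$ members and radius $5\lambda KR_1\le R/2$.
3. Replace $R$ by $\lfloor R/2\rfloor$.

Finally, compute $\mathcal D_R(x,[n])$ for every member $x$. Return the $\prec$-least assignment found with image $b$, or report infeasibility if there is none. If the instance is feasible, one of these tables contains $z$, so the answer is correct.

There are $O(\log 2n)$ rounds. Every list has size $(\lambda\Delta)^{O(m)}$, whether or not the instance is feasible. The total time is therefore $(\lambda\Delta)^{O(m)}L^{O(1)}$. Applying $t^m\le m!\,e^t$ with $t=\log_2(2mn\Delta)$ gives $\lambda^m\le(2m)^{O(m)}(n\Delta)^{O(1)}$. The theorem follows. ∎

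## 8. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2.** Write $\xi=(x,y)$ for the vector of all $N$ variables, $E$ for the full equality matrix, and $F$ for the objective.

*Circuits.* A circuit is a primitive integer vector in $\ker E$ with minimal support. Suppose a circuit meets $k$ of the blocks $y^\tau$. Its support has at least $2k$ and at most $m+k+1$ elements, so $k\le m+1$. By Cramer's rule, its entries are bounded by $\Gamma=((2m+1)\Delta)^{2m+1}$. Put $P=2N\Gamma$.

*Proximity.* Let $\delta$ be a power of two, and let $\xi$ be optimal among the feasible points of $\xi+2\delta\mathbb Z^N$. Among the optimal feasible points of $\xi+\delta\mathbb Z^N$, let $\xi'$ be closest to $\xi$ in $\ell_1$. We claim $\|\xi'-\xi\|_\infty\le P\delta$.

Write $(\xi'-\xi)/\delta$ as a nonnegative combination of at most $N$ circuits that are sign-compatible with it. Suppose a circuit $g$ has coefficient at least 2. Then $\xi+2\delta g$ and $\xi'-2\delta g$ are feasible, and separable convexity gives
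$$F(\xi+2\delta g)+F(\xi'-2\delta g)\le F(\xi)+F(\xi').$$
Since $F(\xi+2\delta g)\ge F(\xi)$, the point $\xi'-2\delta g$ is a closer optimum, a contradiction. So all coefficients are less than 2, which proves the claim.

*One scaling step.* Form a multiple-choice instance with target 0 and the following bricks.

- For each $x_j$, each sign and each $1\le k\le P$ with $x_j\pm k\delta\in[l_j,u_j]$, create a brick with two options. One has vector 0 and cost 0. The other has vector $\pm A_j$ and cost $f_j(x_j\pm k\delta)-f_j(x_j\pm(k-1)\delta)$.
- For each $y_j^\tau$, create $\min\{P,\lfloor y_j^\tau/\delta\rfloor\}$ bricks. Each has one option for every index $j'$ of block $\tau$, with vector $(D_\tau)_{j'}-(D_\tau)_j$ and cost $\delta(c_{j'}^\tau-c_j^\tau)$. This option moves $\delta$ units from $j$ to $j'$.

Every solution gives a feasible point of $\xi+\delta\mathbb Z^N$. By convexity, the change in $F$ is at most the cost of the solution. The point $\xi'$ is represented with cost exactly $F(\xi')-F(\xi)$. There are at most $2NP$ bricks, with entries bounded by $2\Delta$. So Theorem 1 finds an optimum over $\xi+\delta\mathbb Z^N$ in time $(m\Delta)^{O(m)}L^{O(1)}$.

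Given a feasible point, start with $2\delta$ larger than every variable range, and halve $\delta$ down to 1. This takes $O(L)$ steps.

To find a feasible point, start with any integer point that satisfies the bounds and block sums. Add $m$ slack variables that absorb its residual, bounded in absolute value by that residual. Minimize the sum of their absolute values by the same procedure. ∎

**Proof of Corollary 3.** Theorem 1 solves $Ax=b$, $x\in\{0,1\}^n$, with $A\in\{0,1\}^{m\times n}$, in time $2^{O(m\log m)}\mathrm{poly}(n)$. By the equivalence in [RW], the ILP Hypothesis is false.

Inequalities are handled by bounded slack variables. Weighted Set Multicover and the decision version of discrepancy minimization are then bounded programs with $O(k)$ rows and $\Delta=O(1)$.

For the string problems, use one block per position and one option per letter. The vector of an option records which of the $k$ strings it mismatches.

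For Swap Bribery, use the formulations of [KKM], which have one block per voter type and $k!$ options per block. Natural scoring protocols need at most $k$ rows with $\Delta\le k$. C1 rules need at most $3^{k^2}$ programs, each with at most $k^2$ rows and $\Delta=1$. Theorem 2 gives the stated bounds. ∎
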